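\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[headings]{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\Qtr}{\Q^{\mathrm{tr}}}
\newcommand{\Ztr}{\Z^{\mathrm{tr}}}
\newcommand{\Qab}{\Q^{\mathrm{ab}}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\xx}{\mathsf{x}}
\newcommand{\tle}{\trianglelefteq}
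\newcommand{\sq}[1]{\langle #1\rangle}
\newcommand{\Gal}{\mathrm{Gal}}

\title{Existential definability without diophantine stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The vocabulary of diophantine definitions is reviewed in \S\ref{history}. We write $\Qtr$ for the field of all totally real algebraic numbers, $\Ztr$ for its ring of integers, and $\Qab$ for the maximal abelian extension of $\Q$. As in \cite{MRS}, boldface letters stand for subfields of $\bar\Q$ whose degree may be infinite, and $\oo_\bL$ is the ring of integers of $\bL$.

The following statement is a consequence of Theorems \ref{uniform} and \ref{finite} below.

\begin{theorem}\label{main}
Suppose that the field $\bL$ is
\begin{enumerate}
\item totally real, or
\item a quadratic extension of a totally real field, or
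\item a finite extension of $\Qtr$.
\end{enumerate}
Then $\Z$ is diophantine over $\oo_\bL$, and so is $\oo_K$ for every number field $K\subset\bL$.
\end{theorem}

Mazur, Rubin and Shlapentokh \cite[Theorem 1.1]{MRS} proved that $\oo_K$ is diophantine over $\oo_\bL$ when $\bL$ is a number field or satisfies (1) or (2), \emph{provided} that some abelian variety $A/K$ has $A(K)$ infinite and $A(\bL)/A(K)$ torsion. For number fields, the work of Koymans and Pagano \cite{KP} and of Alp\"oge, Bhargava, Ho and Shnidman \cite{ABHS} made this proviso unnecessary. Theorem \ref{main} removes it in both of the remaining cases. This cannot be done by constructing suitable abelian varieties: an algebraic extension of $\Qtr$ is ample \cite{Pop}, so every nonzero abelian variety over it has infinite rank \cite{FP}.

\begin{corollary}\label{abelian}
The ring $\Z$ is diophantine over $\Ztr$, and over the ring of integers of every abelian extension of $\Q$, including $\Qab$. Hilbert's Tenth Problem has a negative answer over all of these rings.
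\end{corollary}

This proves Conjecture 1.9 of \cite{MRS}, which concerns certain subfields of index $7$, $11$ or $13$ in $\Qab$, together with the stronger form stated there and repeated in \cite{MRS2}.

If we keep the abelian variety, the three cases of \cite{MRS} can be replaced by one larger class of fields (see Theorem \ref{stable}).

\begin{theorem}\label{main2}
Let $\bL$ be any finite extension of a totally real field, and let $K\subset\bL$ be a number field. If there is an abelian variety $A/K$ with $A(K)$ infinite and $A(\bL)/A(K)$ torsion, then $\oo_K$ and $\Z$ are diophantine over $\oo_\bL$.
\end{theorem}

We do not know whether the abelian variety can be dropped from Theorem \ref{main2} in general; see Question \ref{q1}.

The proof of Theorem \ref{main} runs as follows. Over a ring of totally real integers, sums of squares let us impose inequalities between heights. We study a recurrence on $\PP^1$ depending on two weights $a,b$, along which heights obey a linear recurrence up to small errors. If $a/b$ is irrational the recurrence can be continued forever, and since heights are nonnegative this forces an inequality among the first three heights. For infinitely many rational values of $a/b$ the recurrence stops, and the inequality fails. Its failure is therefore a certificate that $a/b$ is rational. The inequality has the irrational coefficient $2+\sqrt3$, which we produce from the Cauchy--Schwarz inequality on an elliptic curve. The rank of that curve over $\bL$ plays no role.

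\part{Diophantine definitions over rings of algebraic integers}

\section{Hilbert's Tenth Problem in infinite extensions}\label{history}

\begin{definition}
A subset $Y\subset R^n$ is \textbf{diophantine over} the ring $R$ if it is the projection to $R^n$ of the solution set in $R^{n+m}$ of a finite system of polynomial equations over $R$. The system is a \textbf{diophantine definition} of $Y$, and the values of the last $m$ variables are \textbf{witnesses}.
\end{definition}

By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Da}, every computably enumerable subset of $\Z^n$ is diophantine over $\Z$. Consequently, if $\Z$ is diophantine over $R$, then Hilbert's Tenth Problem over $R$ has a negative answer.

Denef \cite{De2} and Denef and Lipshitz \cite{DL} defined $\Z$ over the integers of totally real number fields and of their quadratic extensions. We now know that $\Z$ is diophantine over $\oo_K$ for every number field $K$ (\cite[Theorem 1.2]{KP}; see also \cite{ABHS}). We use this only to pass from $\oo_K$ to $\Z$ in Theorems \ref{main2} and \ref{stable}.

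In infinite degree some hypothesis is needed, because Rumely \cite{Ru1} showed that Hilbert's Tenth Problem is decidable over the ring $\bar\Z$ of all algebraic integers. The diophantine definitions of $\Z$ in \cite{Sh2,MRS} need an abelian variety whose rank does not grow. More is known about first-order definitions. J.~Robinson \cite{Rob} gave one for $\Z$ in $\Ztr$. Recently Springer \cite{Sp2} gave one in $\oo_{\Qab}$, and Mazur, Rubin and Shlapentokh \cite{MRS2} gave one in the integers of every abelian extension of $\Q$. These formulas use universal quantifiers. Springer \cite{Sp1} also showed that $\Ztr$ is diophantine over the integers of $\Qtr(i)$.

Several ideas below come from elsewhere. The model for Part 2 is Lesieutre's example \cite{Le} of a real divisor, on a family of rational surfaces, that is nef on the very general fiber but not on countably many others. Letting the parameters of a birational map evolve by a linear recurrence is the method of deautonomisation in discrete dynamics \cite{MWGR}. Garcia-Fritz, Pasten and Vidaux \cite{GPV} proved that Hilbert's Tenth Problem over $\Q$ with height comparisons is undecidable, using canonical heights on an elliptic curve. Combining a congruence with a bound to force an element into a subfield goes back to \cite{DL,De2}; our version is close to \cite{MRS} and to Poonen's account \cite{Po}. The bound we use for it, Lemma \ref{runge}, is a variant of Runge's method.

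\section{Main theorems: definitions of $\Z$ and of other subsets}

\begin{theorem}\label{uniform}
There is one finite system of polynomial equations, with coefficients in $\Z$, that is a diophantine definition of $\Z$ over every subring of the ring of integers of $\Qtr(i)$.
\end{theorem}

Every totally real field and every abelian extension of $\Q$ lies in $\Qtr(i)$, so Corollary \ref{abelian} follows.

\begin{theorem}\label{finite}
\begin{enumerate}
\item If $\bL$ is a quadratic extension of a totally real field, then $\Z$ is diophantine over $\oo_\bL$.
\item If $\bL$ is a finite extension of $\Qtr$, then $\Ztr$ and $\Z$ are diophantine over $\oo_\bL$.
\end{enumerate}
\end{theorem}

Once $\Z$ is diophantine, so is $\oo_K$ for each number field $K\subset\bL$, since it is the $\Z$-span of an integral basis. Thus Theorem \ref{main} follows from these two theorems, and Theorem \ref{main2} from the next one.

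\begin{theorem}\label{stable}
Let $\bL$ be a finite extension of a totally real field, and let $\bK\subset\bL$ be a number field or a totally real field. Suppose that $A/\bK$ is an abelian variety, that $A(\bK)$ has a point of infinite order, and that $A(\bL)/A(\bK)$ is torsion. Then $\Z$ is diophantine over $\oo_\bL$.
\end{theorem}

For all these fields we also obtain an analogue of the Davis--Putnam--Robinson--Matiyasevich theorem. Fix a computable presentation of $\bar\Q$.

\begin{theorem}\label{dprm}
Let $\bL$ be a finite extension of a totally real field such that $\Z$ is diophantine over $\oo_\bL$, and let $K\subset\bL$ be a number field. If $S\subset\bar\Z^n$ is computably enumerable and stable under $\Gal(\bar\Q/K)$, then $S\cap\oo_\bL^n$ is diophantine over $\oo_\bL$.
\end{theorem}

\section{Existential definitions and heights}

\subsection*{Heights}
Let $k$ be a number field. At each place $\nu$ we use the absolute value that extends a standard one on $\Q$, and we put $\|u\|=\max(|u_1|,|u_2|)$ for $u=(u_1,u_2)$. Sums over places are weighted by $[k_\nu:\Q_\nu]/[k:\Q]$. The height of the point of $\PP^1$ represented by $u$ is $h(u)=\sum_\nu\log\|u\|\ge0$. We put $h(\alpha)=h(\alpha:1)$, so that $h(\alpha\pm\beta)\le h(\alpha)+h(\beta)+\log2$.

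For a nonzero algebraic integer $\beta$, let $\nn(\beta)$ be the average of $\log|\beta'|$ over the complex conjugates $\beta'$ of $\beta$. Then
\begin{equation}\label{norm}
0\le\nn(\beta)\le h(\beta),\qquad \nn(\beta\gamma)=\nn(\beta)+\nn(\gamma).
\end{equation}
In particular $\nn(\beta)\le\nn(\gamma)$ if $\beta$ divides $\gamma\ne0$.

\subsection*{Inequalities}
Write $\alpha\tle\beta$ for the diophantine condition that $\beta-\alpha$ is a sum of four squares. Over $\Z$ it is equivalent to $\alpha\le\beta$. Over $\Ztr$ it implies $\tau(\alpha)\le\tau(\beta)$ for every real embedding $\tau$.

A pair $u$ is \textbf{primitive} if $u_1z_1+u_2z_2=1$ for some $z_1,z_2$ in the ring. Put $\sq u=u_1^2+u_2^2$. The finite places contribute nothing to the height of a primitive pair, so for primitive $u\in(\Ztr)^2$ we have
\begin{equation}\label{euclid}
h(u)\le\tfrac12\nn(\sq u)\le h(u)+\tfrac12\log2 .
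\end{equation}

\subsection*{Congruences}
For $x,x'\in\bar\Q$ and $y\in\bar\Q^\times$, write $x\equiv x'\pmod y$ if $v(x-x')\ge v(y)$ for every nonarchimedean valuation $v$ of $\bar\Q$ with $v(y)>0$. For algebraic integers this has its usual meaning.

We represent elements of $\bL$ as fractions of elements of $\oo_\bL$. By the first part of the next lemma, which is due to Denef, we may then let variables range over $\bL$ and speak of subsets of $\bL^n$ that are diophantine over $\oo_\bL$.

\begin{lemma}\label{basic}
The relations $x\ne0$ and $x\equiv0\pmod y$ are diophantine over $\oo_\bL$, by equations with coefficients in $\Z$. The witnesses may be taken in $\oo_k$, for any number field $k$ containing the arguments.
\end{lemma}

\begin{proof}
An algebraic integer $x$ is nonzero if and only if it divides $(2z_1-1)(3z_2-1)$ for some integral $z_1,z_2$. These may be found in $\oo_k$ by the Chinese remainder theorem.

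We claim that $x\equiv0\pmod y$ if and only if there are integral $z_1,z_2,z_3$ with $z_1=1+yz_2$ and $z_1x=yz_3$. If they exist and $v(y)>0$, then $v(z_1)=0$, so $v(x)\ge v(y)$. Conversely, the congruence says that the numerator ideal of $y$ in $\oo_k$ is prime to the denominator ideal of $x/y$. Take $z_1$ congruent to $1$ modulo the first ideal and to $0$ modulo the second.
\end{proof}

\part{On a recurrence on the projective line}

\section{Balanced triples}

For $u=(u_1,u_2)$ and $v=(v_1,v_2)$ put
\[
[u,v]=u_1v_2-u_2v_1,\qquad F(u)=u_1^6+u_2^6,\qquad G(u)=(-u_2^5,\,u_1^5).
\]
Then $[u,G(u)]=F(u)$. Throughout Part 2 all points and weights are defined over $\Qtr$, so $F(u)\ne0$ whenever $u\ne0$.

\begin{definition}
Let $x,y,z\in\PP^1(\Qtr)$ be represented by vectors $u,v,w$. The triple $(x,y,z)$ is \textbf{$(a,b)$-balanced} if $x\ne y$, $y\ne z$, and
\begin{equation}\label{balanced}
a\,\frac{u}{[v,u]}+b\,\frac{w}{[v,w]}=(a+b)\,\frac{G(v)}{F(v)}.
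\end{equation}
\end{definition}

The condition does not depend on the choice of $u,v,w$, and it holds if and only if $(z,y,x)$ is $(b,a)$-balanced. When $a+b\ne0$, it says that $G(y)$ is the barycenter of $x$ and $z$, with weights $a$ and $b$, on the affine line $\PP^1\setminus\{y\}$.

\begin{lemma}\label{step}
Let $x\ne y$ be represented by $u,v$, put $\delta=[u,v]$, and suppose $c\ne0$. There is a unique $z$ such that $(x,y,z)$ is $(b,c)$-balanced. It is represented by
\begin{equation}\label{vtilde}
\tilde v=\frac{bF(v)\,u+(b+c)\,\delta\,G(v)}{\delta^2},\qquad\text{and}\qquad [v,\tilde v]=\frac{cF(v)}{\delta}.
\end{equation}
\end{lemma}

\begin{proof}
The formula for $[v,\tilde v]$ follows from $[v,G(v)]=F(v)$. The equation for a vector $w$ representing $z$ reads $cw/[v,w]=\delta\tilde v/F(v)$. It holds exactly when $w$ is a nonzero multiple of $\tilde v$.
\end{proof}

The next proposition is the heart of the paper. The hypothesis $a+c=4b$ is what makes a pole cancel in its proof.

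\begin{proposition}\label{key}
There is an absolute constant $C_1$ with the following property. Suppose that $a+c=4b$ and $ac(a+b)(b+c)\ne0$, that $(x_0,x_1,x_2)$ is $(a,b)$-balanced, and that $(x_1,x_2,x_3)$ is $(b,c)$-balanced. Then
\[
\bigl|h(x_3)-5h(x_2)+5h(x_1)-h(x_0)\bigr|\le 2h(a:b)+C_1 .
\]
\end{proposition}

\begin{proof}
Reversing the order of the points changes the sign of the expression inside the absolute value, and $h(c:b)\le h(a:b)+\log5$. So it is enough to bound that expression from above.

Represent $x_1,x_2$ by $u,v$ and put $\delta=[u,v]$. By Lemma \ref{step}, $x_3$ is represented by the vector $\tilde v$ of \eqref{vtilde}, and $x_0$ by
\begin{equation}\label{utilde}
\tilde u=\frac{bF(u)\,v-(a+b)\,\delta\,G(u)}{\delta^2},\qquad\text{with}\qquad [u,\tilde u]=-\frac{aF(u)}{\delta}.
\end{equation}
Fix a place $\nu$ of a number field $k$ containing all the data. We write $\ll$ for an inequality that holds up to an absolute constant factor if $\nu$ is archimedean, and with factor $1$ otherwise. Put
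\[
\mu^-=\frac{\|\tilde u\|\,\|v\|}{\|u\|^4},\qquad
\mu^+=\frac{\|\tilde v\|\,\|u\|}{\|v\|^4},\qquad
\kappa=\max(|a|,|b|).
\]
The numbers $\mu^\pm$ do not change when $u$ or $v$ is multiplied by an element of $k_\nu^\times$. Note also that $|c|\ll\kappa$.

From \eqref{utilde} we get $(a+b)G(u)=-(b/a)[u,\tilde u]\,v-\delta\tilde u$. Since $\|G(u)\|=\|u\|^5$, this gives
\begin{equation}\label{lower}
|a+b|\ll\frac{\kappa}{|a|}\,\mu^-.
\end{equation}
Next we claim that
\begin{equation}\label{upper}
\mu^+\ll\max\Bigl(\kappa,\ \frac{\kappa}{|a|}\,\mu^-\Bigr).
\end{equation}
Scale so that $\|u\|=\|v\|=1$. If $|\delta|\ge1/2$ in the archimedean case, or $|\delta|=1$ in the other, then \eqref{vtilde} gives $\mu^+\ll\kappa$. Assume that this is not so. The substitution $(u_1,u_2)\mapsto(u_2,-u_1)$ preserves $F$, the bracket and the norm, and commutes with $G$, so we may suppose $|u_2|=1$. Then $|v_2|\ge1/2$ in the archimedean case and $|v_2|=1$ in the other. After rescaling we therefore have $u=(s,1)$ and $v=(t,1)$ with $|s|,|t|\ll1$, and $\delta=s-t$. It now suffices to show that $\|\tilde v\|\ll\max(\kappa,\kappa\|\tilde u\|/|a|)$.

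The second coordinates of $\tilde u$ and $\tilde v$ satisfy
\[
\tilde u_2-\tilde v_2=\frac{1}{s-t}\Bigl(b\,\frac{s^6-t^6}{s-t}-(a+b)s^5-(b+c)t^5\Bigr).
\]
The polynomial in parentheses takes the value $(4b-a-c)s^5=0$ at $t=s$. Hence $\tilde u_2-\tilde v_2$ is a fixed polynomial in $a,b,s,t$ with integer coefficients, linear and homogeneous in $(a,b)$. It follows that $|\tilde v_2|\ll\max(\kappa,\|\tilde u\|)$. Moreover
\[
[v,\tilde v]=\frac{cF(v)}{\delta}=-\frac ca\,[u,\tilde u]-c\,\frac{s^6-t^6}{s-t},
\]
so $|[v,\tilde v]|\ll\max(\kappa,\kappa\|\tilde u\|/|a|)$. Since $\tilde v_1=t\tilde v_2-[v,\tilde v]$, this proves \eqref{upper}.

Combining \eqref{lower}, \eqref{upper} and $|a+b|\ll\kappa$, we find
\[
\mu^+\ll\frac{\kappa^2}{|a|\,|a+b|}\,\mu^-.
\]
Take logarithms and sum over $\nu$. By the product formula,
\[
h(x_3)+h(x_1)-4h(x_2)\le h(x_0)+h(x_2)-4h(x_1)+2h(a:b)+O(1).\qedhere
\]
\end{proof}

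\section{Irrational weights and rational weights}

Let $\lambda=2+\sqrt3$, so that $\lambda^2=4\lambda-1$. Define $U_0=0$, $U_1=1$ and $U_{n+1}=4U_n-U_{n-1}$. By induction $\lambda^n=U_{n+1}-U_n\lambda^{-1}$, and taking norms gives
\begin{equation}\label{pell}
U_{n+1}^2-4U_{n+1}U_n+U_n^2=1.
\end{equation}

\begin{proposition}\label{irrational}
There is an absolute constant $C_2$ such that, if $a,b\in\Qtr$ are linearly independent over $\Q$ and $(x_0,x_1,x_2)$ is $(a,b)$-balanced, then
\[
\lambda\bigl(h(x_1)-h(x_2)\bigr)-\bigl(h(x_0)-h(x_1)\bigr)\le3h(a:b)+C_2 .
\]
\end{proposition}

\begin{proof}
Put $c_0=a$, $c_1=b$ and $c_{n+1}=4c_n-c_{n-1}$. Consecutive terms remain linearly independent over $\Q$, so $c_n\ne0$ and $c_n+c_{n+1}\ne0$ for all $n$. By Lemma \ref{step} the triple extends to an infinite sequence in which $(x_n,x_{n+1},x_{n+2})$ is $(c_n,c_{n+1})$-balanced.

Let $d_n=h(x_{n+1})-h(x_n)$. Since $h(c_n:c_{n+1})\le h(a:b)+n\log5$, Proposition \ref{key} gives
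\[
d_{n+2}-4d_{n+1}+d_n\le\epsilon_n:=2h(a:b)+2n\log5+C_1 .
\]
For $g_n=\lambda d_{n+1}-d_n$ this says $g_{n+1}\le\lambda g_n+\lambda\epsilon_n$. Therefore
\[
\lambda^{-n}g_n\le\gamma:=g_0+\sum_{j\ge0}\lambda^{-j}\epsilon_j\qquad(n\ge0).
\]
If $\gamma<0$, then $\lambda d_{n+1}\le d_n+\gamma$ for all $n$. It follows that $\limsup d_n\le\gamma/(\lambda-1)<0$, and so $h(x_n)\to-\infty$, which is absurd. Hence $-g_0\le\sum_j\lambda^{-j}\epsilon_j$. This is the assertion, because $2\sum_j\lambda^{-j}<3$.
\end{proof}

\begin{proposition}\label{rational}
Fix $n\ge1$. There are $(U_{n+1},U_n)$-balanced triples $(x_0,x_1,x_2)$ in $\PP^1(\Q)$ for which
\[
h(x_0)-h(x_1)=(\lambda^{n+1}+\lambda^{-n-1})H+O(1),\qquad
h(x_1)-h(x_2)=(\lambda^{n}+\lambda^{-n})H+O(1),
\]
with $H$ arbitrarily large. The implied constants depend only on $n$.
\end{proposition}

\begin{proof}
Let $\xi_0\in\PP^1(\Q)$ be represented by $u=(s,t)$, and put $H=h(\xi_0)$. Let $\xi_1$ be represented by $v=G(u)$. Then $[u,v]=F(u)\ne0$ and $h(\xi_1)=5H$. For $j\ge1$ define $\xi_{j+1}\in\PP^1(\Q)$ by requiring $(\xi_{j-1},\xi_j,\xi_{j+1})$ to be $(U_j,U_{j+1})$-balanced.

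By \eqref{vtilde} with $(b,c)=(1,4)$, the point $\xi_2$ is represented by
\[
\frac{F(v)\,u+5F(u)\,G(v)}{F(u)^2}=\bigl(s\,q(s^6,t^6),\ t\,q(t^6,s^6)\bigr),
\]
where $q(X,Y)=-4X^3+3X^2Y-2XY^2+Y^3$. Here we used the identity $X^5+Y^5-5X^4(X+Y)=(X+Y)^2q(X,Y)$. We have $q(1,0)\ne0$, and the forms
\begin{align*}
q(Y,X)+q(X,Y)&=-(X+Y)(3X^2-4XY+3Y^2),\\
q(Y,X)-q(X,Y)&=5(X-Y)(X^2+Y^2)
\end{align*}
have no common zero. So the two coordinates of $\xi_2$ are coprime forms of degree $19$ in $s,t$, and $h(\xi_2)=19H+O(1)$.

Since $\lambda+\lambda^{-1}=4$ and $\lambda^2+\lambda^{-2}=14$, the estimate
\[
h(\xi_j)-h(\xi_{j-1})=(\lambda^j+\lambda^{-j})H+O_j(1)
\]
holds for $j=1,2$. It follows for all $j$ by induction from Proposition \ref{key}. Now take $(x_0,x_1,x_2)=(\xi_{n+1},\xi_n,\xi_{n-1})$.
\end{proof}

For these triples the left side of the inequality in Proposition \ref{irrational} equals $(\lambda^{1-n}-\lambda^{-n-1})H+O(1)$, which tends to $+\infty$ with $H$.

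\part{Proof of the main theorems}

\section{Totally real fields}

\begin{proposition}\label{pairs}
There is a condition $\Pi(a,b)$, asserting the solvability of a system of polynomial equations with coefficients in $\Z$, such that:
\begin{enumerate}
\item if $\Pi(a,b)$ holds over $\Ztr$, then $a$ and $b$ are coprime rational integers;
\item $\Pi(U_{n+1},U_n)$ holds over $\Z$ for every $n\ge1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $E$ be the elliptic curve $y^2=x^3-2$, on which $P_0=(3,5)$ has infinite order. Write $\xx(P)$ for the first coordinate of a point $P$. The canonical height $\hat h$ is a nonnegative quadratic form on $E(\bar\Q)$ with $\hat h(P_0)>0$. We normalize it so that $\hat h(P)=h(\xx(P))+O(1)$, uniformly on $E(\bar\Q)$ (see \cite[\S VIII.9]{Si}).

Let $C$ be a positive integer, to be chosen below. The condition $\Pi(a,b)$ is the conjunction of the following.
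\begin{enumerate}[(a)]
\item $a^2-4ab+b^2=1$.
\item There are primitive pairs $u,v,w$ representing an $(a,b)$-balanced triple $(x_0,x_1,x_2)$.
\item There are affine points $P,Q$ of $E$ over the fraction field, with $\xx(P)\ne\xx(Q)$, and primitive pairs $p,q,r$ representing $\xx(P)$, $\xx(Q)$, $\xx(P+Q)$.
\item These satisfy
\[
\sq p\sq w\tle\sq v,\qquad \sq q\sq w^3\tle\sq v^3,\qquad C\sq u^2(a^2+b^2)^6\tle\sq r\sq v^2 .
\]
\end{enumerate}
We write coordinates as fractions, use the chord formula for $\xx(P+Q)$, clear denominators, and express each inequation $z\ne0$ by $1\tle z^2$. This turns (a)--(d) into a system of equations over $\Z$. Put
\[
\Delta=h(x_0)-h(x_1),\qquad\Delta'=h(x_1)-h(x_2).
\]

Suppose that $\Pi(a,b)$ holds over $\Ztr$. By (a) the pair $(a,b)$ is primitive. By (d) and \eqref{euclid},
\begin{gather*}
\hat h(P)\le\Delta'+O(1),\qquad \hat h(Q)\le3\Delta'+O(1),\\
\hat h(P+Q)\ge2\Delta+6h(a:b)+\tfrac12\log C-O(1),
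\end{gather*}
with absolute implied constants. As $\hat h$ is a nonnegative quadratic form,
\[
\hat h(P+Q)\le(1+\sqrt3)\,\hat h(P)+(1+1/\sqrt3)\,\hat h(Q)\le2\lambda\Delta'+O(1).
\]
Hence $\lambda\Delta'-\Delta\ge3h(a:b)+\frac14\log C-O(1)$. Fix $C$ so large that the right side exceeds $3h(a:b)+C_2$. Proposition \ref{irrational} then shows that $a$ and $b$ are linearly dependent over $\Q$.

Write $(a,b)=\varepsilon(a_0,b_0)$ with $a_0,b_0$ coprime rational integers. Then $\varepsilon\in\Ztr$, and by (a) $\varepsilon^2$ is the inverse of a rational integer. So $\varepsilon=\pm1$, which proves (1).

For (2), condition (a) is \eqref{pell}. Take the triples of Proposition \ref{rational}, and let $P=jP_0$ and $Q=lP_0$, where
\[
j=\Bigl\lfloor\sqrt{\Delta'/\hat h(P_0)}\Bigr\rfloor-1,\qquad l=\Bigl\lfloor\sqrt{3\Delta'/\hat h(P_0)}\Bigr\rfloor-1 .
\]
Let $H\to\infty$. Eventually $0<j<l$, so (c) holds. Both $\Delta'-\hat h(P)$ and $3\Delta'-\hat h(Q)$ tend to $+\infty$. So does
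\[
\hat h(P+Q)-2\Delta=2(\lambda\Delta'-\Delta)+O(\sqrt H)=2(\lambda^{1-n}-\lambda^{-n-1})H+O(\sqrt H).
\]
Represent all the points by pairs of coprime integers. By \eqref{euclid}, for large $H$ the three relations in (d) hold as inequalities between rational integers. Lagrange's four-square theorem supplies the remaining witnesses.
\end{proof}

\begin{theorem}\label{real}
There is a system of polynomial equations over $\Z$, with a distinguished variable $t$, such that $t\in\Z$ in every solution over $\Ztr$, and every $t\in\Z$ occurs in a solution over $\Z$.
\end{theorem}

\begin{proof}
Consider the condition on $\alpha$ that there exist $a,b,a',b',z$ with
\begin{equation}\label{alpha}
\Pi(a,b),\qquad\Pi(a',b'),\qquad b'=zb,\qquad b\mid za-\alpha a',\qquad 4\alpha^2+1\tle b^2 .
\end{equation}
Suppose that it holds over $\Ztr$. Then $a,b,a',b'\in\Z$ and $b\ne0$, so $z\in\Z$. Since $a'$ is prime to $b'$, it is prime to $b$. Thus $\alpha$ is congruent modulo $b$ to a rational integer. If $\alpha'$ is a conjugate of $\alpha$, then $(\alpha-\alpha')/b$ is an algebraic integer. By the last relation in \eqref{alpha}, all its conjugates have absolute value less than $1$, so it is zero. Therefore $\alpha\in\Z$.

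Conversely, let $\alpha=m$ be a positive integer. Raising $\lambda^n=U_{n+1}-U_n\lambda^{-1}$ to the $m$-th power gives
\[
U_{mn+1}\equiv U_{n+1}^m,\qquad U_{mn}\equiv mU_{n+1}^{m-1}U_n\pmod{U_n^2}.
\]
So for large $n$, \eqref{alpha} holds over $\Z$ with $(a,b)=(U_{n+1},U_n)$ and $(a',b')=(U_{mn+1},U_{mn})$. Finally, require $t$ to be the difference of two elements satisfying \eqref{alpha}.
\end{proof}

\begin{corollary}\label{sandwich}
Let $\bL$ be any subfield of $\bar\Q$. If some set $Y$ with $\Z\subset Y\subset\Ztr\cap\oo_\bL$ is diophantine over $\oo_\bL$, then so is $\Z$.
\end{corollary}

\begin{proof}
Take the system of Theorem \ref{real} and require every variable to lie in $Y$.
\end{proof}

\section{Norm inequalities and congruences in finite extensions}\label{bounds}

From now on $\bL$ is a finite extension of a totally real field. It lies in a field $\bM=K_1\Qtr$, where $K_1$ is a finite Galois extension of $\Q$ containing $i$. Let $g=[\bM:\Qtr]$.

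The field $\bM$ is Galois over $\Q$. So for each embedding $\tau:\bM\to\C$ there is an involution $\sigma_\tau\in\Gal(\bM/\Qtr)$ with $\tau\circ\sigma_\tau=\bar\tau$. Let $\mathcal C$ be the set of these involutions. It has fewer than $g$ elements. An element of $\bM$ has a real conjugate if and only if some $\sigma\in\mathcal C$ fixes it, and it is totally real if and only if they all do.

\subsection*{Norm inequalities}

\begin{lemma}\label{runge}
Let $m=2g+3$, let $N$ be an integer sufficiently large in terms of $g$, and put $\Phi(X)=\prod_{j=1}^m(X-jN)$. If $y\in\oo_\bM$ has no real conjugate, then $\nn(\Phi(y))\ge h(y)+2$.
\end{lemma}

\begin{proof}
Let $\tau$ be an embedding, let $z=\tau(y)$, and choose $j_0$ to minimize $|z-j_0N|$. Then
\[
|z-j_0N|\ge|\mathrm{Im}\,z|=\tfrac12|\tau(y-\sigma_\tau y)|.
\]
For $j\ne j_0$ we have $|z-jN|\ge N/2$, and hence also $(2m+1)|z-jN|\ge\max(1,|z|)$. Use the first of these bounds for one $j\ne j_0$ and the second for the other $m-2$. No element of $\mathcal C$ fixes $y$, so we obtain
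\[
\log|\Phi(z)|\ge\log\frac N4+(m-2)\bigl(\log^+|z|-\log(2m+1)\bigr)-\sum_{\sigma\in\mathcal C}\log^+\frac1{|\tau(y-\sigma y)|}.
\]
Average this over the embeddings of a finite Galois extension of $\Q$ in $\bM$ that contains $y$. The average of $\log^+|z|$ is $h(y)$. Each term of the last sum has average at most $h(y-\sigma y)\le2h(y)+\log2$. Thus
\[
\nn(\Phi(y))\ge(m-2-2g)\,h(y)+\log N-O_g(1).\qedhere
\]
\end{proof}

\begin{corollary}\label{D}
Let $D(X)=\Phi(3X+i)\Phi(3X-i)\in\Z[X]$. For every $\alpha\in\oo_\bM$ we have $D(\alpha)\ne0$ and
$\nn(D(\alpha))>2h(\alpha)+\log2$.
\end{corollary}

\begin{proof}
Since $2i/3$ is not an algebraic integer, neither of $3\alpha\pm i$ is fixed by an element of $\mathcal C$. Apply Lemma \ref{runge} to both, and use $h(3\alpha\pm i)\ge h(\alpha)-\log2$.
\end{proof}

\subsection*{The congruence argument}
Say that a set $\calS\subset\bL$ \textbf{approximates the integers} if, for all positive integers $n$ and $B$, some $s\in\calS$ satisfies $s\equiv n\pmod B$.

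\begin{proposition}\label{capture}
Let $\bK$ be a subfield of $\bL$. Suppose that $\calS\subset\bK$ is diophantine over $\oo_\bL$ and approximates the integers. Then some set $Y$ with $\Z\subset Y\subset\oo_\bK$ is diophantine over $\oo_\bL$.
\end{proposition}

\begin{proof}
Let $Y_0$ be the set of $\alpha\in\oo_\bL$ for which there are $s_0,s_1\in\calS$ with
\[
s_0\ne0,\qquad s_0\equiv0\pmod{D(\alpha)},\qquad\alpha\equiv s_1\pmod{s_0}.
\]
It is diophantine by Lemma \ref{basic}. Let $\alpha\in Y_0$ and $\sigma\in\Gal(\bar\Q/\bK)$. Then $\sigma\alpha\equiv s_1\equiv\alpha\pmod{s_0}$, so $D(\alpha)$ divides $\sigma\alpha-\alpha$. If $\sigma\alpha\ne\alpha$, then \eqref{norm} gives
\[
\nn(D(\alpha))\le h(\sigma\alpha-\alpha)\le2h(\alpha)+\log2,
\]
contrary to Corollary \ref{D}. Hence $Y_0\subset\oo_\bK$.

Now let $n$ be a positive integer and $B=|D(n)|$, so that $B\ge2$. Choose $s_0\in\calS$ with $s_0\equiv B\pmod{B^2}$. Then $s_0\ne0$ and $s_0\equiv0\pmod B$. Choose a positive integer $B'\equiv0\pmod{s_0}$, and then $s_1\in\calS$ with $s_1\equiv n\pmod{B'}$. This shows that $n\in Y_0$. Let $Y$ be the set of differences of elements of $Y_0$.
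\end{proof}

\section{Quadratic extensions, and abelian varieties}

\subsection*{Quadratic extensions}
The Pell equation used here is the one of \cite{DL}. It was applied in infinite degree in \cite{Sh1} and \cite[\S12]{MRS}.

\begin{proof}[Proof of Theorem \ref{finite}(1)]
Write $\bL=\bK(\sqrt d)$ with $\bK$ totally real and $d\in\oo_\bK$. By Theorem \ref{real} we may assume that $\bL$ is not totally real, so that $d$ has a negative conjugate. Let $k=\Q(d)$, and put $e=-pd$, where $p$ is a prime chosen so that $e$ is not a square in $k$. Consider the solutions in $\oo_\bL$ of
\begin{equation}\label{twist}
x^2-ey^2=1,\qquad x\equiv1\pmod3,\qquad y\equiv0\pmod3 .
\end{equation}

We first show that they lie in $\bK$. Let $\sigma$ generate $\Gal(\bL/\bK)$, and put
\[
\eta=(x+y\sqrt e)(\sigma x-\sigma y\sqrt e).
\]
Let $\tau$ be a complex embedding of $\bL(\sqrt e)$. If $\tau(d)>0$, then $\tau(\bL)\subset\R$ and $\tau(\sqrt e)$ is imaginary, so both factors of $\tau(\eta)$ have absolute value $1$. If $\tau(d)<0$, then $\tau(\sqrt e)$ is real, and the second factor is the complex conjugate of the inverse of the first. In both cases $|\tau(\eta)|=1$. So $(\eta-1)/3$ is an algebraic integer all of whose conjugates have absolute value less than $1$, and $\eta=1$. That is, $x+y\sqrt e=\sigma x+\sigma y\sqrt e$. The same holds with $-\sqrt e$ in place of $\sqrt e$, and therefore $x,y\in\bK$.

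Let $\calS\subset\bK$ be the diophantine set of quotients $y'/y$, where $(x,y)$ and $(x',y')$ satisfy \eqref{twist} and $y\ne0$. Since $e$ has a positive conjugate, the unit rank of $k(\sqrt e)$ exceeds that of $k$. So $k(\sqrt e)$ has a unit of infinite order with norm $1$ to $k$. Given a positive integer $B$, some positive power $x+y\sqrt e$ of this unit has $x,y\in\oo_k$ with $x\equiv1$ and $y\equiv0\pmod{3B}$, and $y\ne0$. If $x'+y'\sqrt e=(x+y\sqrt e)^n$, then
\[
y'/y\equiv nx^{n-1}\equiv n\pmod B .
\]
Thus $\calS$ approximates the integers. Proposition \ref{capture} and Corollary \ref{sandwich} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
Apply the preceding proof to $\bL=\Qtr(i)$, with $d=-1$, $e=2$ and $k=\Q$. The resulting definition of $\Z$ has coefficients in $\Z$. For a rational integer all the witnesses may be taken in $\Z$: this is clear for \eqref{twist}, and it holds for the others by Lemma \ref{basic} and Theorem \ref{real}. So the same system defines $\Z$ over every ring between $\Z$ and $\oo_\bL$.
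\end{proof}

\subsection*{Abelian varieties}

\begin{proof}[Proof of Theorem \ref{stable}]
Choose a number field $k\subset\bK$ over which $A$ and a point $P$ of infinite order are defined. Embed $A$ in $\PP^r_k$ with its origin at $(1:0:\dots:0)$, and put $t_j=X_j/X_0$. Choose distinct primes $p,q$ above which the closure of $A$ in $\PP^r_{\oo_k}$ is an abelian scheme. Let
\[
\mathcal B=\{Q\in A(\bL): X_0(Q)\ne0,\ t_j(Q)\equiv0\ (\mathrm{mod}\ pq)\text{ for }1\le j\le r\}.
\]
This set is diophantine over $\oo_\bL$.

As in \cite[\S13]{MRS}, we have $\mathcal B\subset A(\bK)$. Indeed, let $Q\in\mathcal B$ and $\sigma\in\Gal(\bar\Q/\bK)$. Then $\sigma Q-Q$ is a torsion point that reduces to the origin at every place above $p$ or $q$. Its order is a power of $p$ and a power of $q$, so it is zero.

Let $\mathcal Z$ be the set of all $t_j(Q)$ with $Q\in\mathcal B$. For $z\in\mathcal Z$ put $f_z=\sum_jz^jt_j$, and let
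\[
\calS=\{f_z(Q')/f_z(Q):z\in\mathcal Z,\ Q,Q'\in\mathcal B,\ f_z(Q)\ne0\}.
\]
This is a subset of $\bK$, diophantine over $\oo_\bL$. We check that it approximates the integers. Fix positive integers $n$ and $B$.

For each finite place $\nu$ of $k$ the group $A(k_\nu)$ is profinite. So as $l$ runs through the factorials, $lP$ and $nlP$ tend to the origin in $A(k_\nu)$. In particular they eventually lie in $\mathcal B$, and $\mathcal Z\cap k$ is infinite. The $\nu$-adic logarithm $\ell_\nu$ of $P$ is a nonzero tangent vector at the origin, and the $dt_j$ span the cotangent space there. We can therefore choose $z\in\mathcal Z\cap k$ with $df_z(\ell_\nu)\ne0$ for all $\nu$ dividing $B$. At these places
\[
f_z(lP)=l\,df_z(\ell_\nu)+O(|l|_\nu^2),
\]
and likewise with $nl$ in place of $l$. Hence $f_z(nlP)/f_z(lP)\to n$ at each of them, as required.

Proposition \ref{capture} now gives a diophantine set $Y$ with $\Z\subset Y\subset\oo_\bK$. If $\bK$ is totally real, apply Corollary \ref{sandwich}. If $\bK$ is a number field, then $\oo_\bK$ is the set of combinations of an integral basis with coefficients in $Y$, so it is diophantine over $\oo_\bL$. Restricting to $\oo_\bK$ the variables in a diophantine definition of $\Z$ over $\oo_\bK$ \cite[Theorem 1.2]{KP} then defines $\Z$ over $\oo_\bL$.
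\end{proof}

\section{Finite extensions of $\Qtr$}

The following lemma belongs to the circle of Fekete--Szeg\H o theorems with reality conditions, for which see \cite{Ru2}. We give a direct proof.

\begin{lemma}\label{fekete}
Let $\rho_1,\dots,\rho_r$ be algebraic integers, each having a real conjugate. There is an $x\in\Ztr$ such that every $x-\rho_j$ is a unit.
\end{lemma}

\begin{proof}
Let $f$ be the product of the distinct minimal polynomials of the $\rho_j$. Factor $f=f_1f_2$ into monic real polynomials, where $f_1$ has the real roots and $f_2$ the others. Adding $\sqrt[3]2$ to the list, we may assume that $\deg f_2=2s>0$. Identify $\mathcal A=\R[X]/(f_2)$ with $\C^s$.

Call a real polynomial \emph{split} if its degree is at least $2s$ and its roots are real and simple. The classes of split polynomials form a nonempty open set $\Omega\subset\mathcal A^\times$. If $W$ is split, so is $W+\epsilon f_2$ for small $\epsilon$, and we can choose $\epsilon$ so that its roots avoid any given finite set. It follows that $\Omega$ is closed under multiplication. If $\Omega$ contains the exponential of a ball of radius $\delta$ in $\C^s$, it therefore contains the exponential of a ball of radius $n\delta$ for every $n$. So $\Omega$ contains a translate of every compact subset of $\mathcal A^\times$.

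Each irreducible factor of $f$ has a real root, and $\Z[X]/(f)$ is an order in a product of number fields. By Dirichlet's unit theorem there is thus a constant $c$ with the following property. Given $\eta\in\mathcal A^\times$ with all $|\eta_j|\ge1$, some unit of $\Z[X]/(f)$ has absolute value at most $e^c$ at every real root of $f$, and has its image in $\mathcal A$ in $\eta\mathcal K$, where
\[
\mathcal K=\{z\in\C^s:e^{-c}\le|z_j|\le e^c\text{ for all }j\}.
\]

Choose $\eta\in\mathcal A^\times$ with $\eta\mathcal K\subset f_1\Omega$. For each large integer $n$, apply this property to $n\eta$, and represent the resulting unit by $V_n\in\Z[X]$ of degree less than $\deg f$. Along a subsequence, $V_n/n$ converges to a real polynomial $V$. This polynomial is divisible by $f_1$, and its class in $\mathcal A$ lies in $f_1\Omega$. Hence $V+fQ=f_1W$ for some $Q\in\R[X]$ and some split $W$ prime to $f_1$. Note that $Q\ne0$, since $\deg f_1W\ge\deg f$.

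Let $Q_n\in\Z[X]$ be obtained by rounding the coefficients of $nQ$, and put
\[
P_n=V_n+f\cdot(X^{1+\deg Q}+Q_n).
\]
This is a monic integer polynomial of degree $1+\deg f_1W$, and $P_n/n\to f_1W$ along the subsequence. The roots of $f_1W$ are real and simple. Counting sign changes, we see that for large $n$ the polynomial $P_n$ has at least $\deg P_n-1$ real roots, so all its roots are real. Let $x$ be one of them. Since $P_n$ and $f$ generate the unit ideal of $\Z[X]$, the number $f(x)$ is a unit, and so is each of its factors $x-\rho_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}(2)]
We use the notation of \S\ref{bounds}. For $\sigma\in\mathcal C$, choose an algebraic integer $\theta_\sigma$ that generates the fixed field of $\sigma$ over $\Qtr$. Let $\Psi\in\Z[X]$ be the product of the minimal polynomials of the numbers
\[
l\theta_\sigma+jN\qquad(\sigma\in\mathcal C,\ 1\le l\le g,\ 1\le j\le m).
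\]
Every root of $\Psi$ has a real conjugate. We claim that
\[
\Ztr=\{x'-x: x,x'\in\oo_\bL,\ \Psi(x)\Psi(x')\in\oo_\bL^\times\}.
\]

Suppose that $x\in\oo_\bL$ and $\Psi(x)$ is a unit, and fix $\sigma\in\mathcal C$. For each $l$ the number $\Phi(x-l\theta_\sigma)$ is a unit. By Lemma \ref{runge}, $x-l\theta_\sigma$ is fixed by some element of $\mathcal C$. Since $|\mathcal C|<g$, the same element $\sigma'$ occurs for two values of $l$. Then $\sigma'$ fixes both $\theta_\sigma$ and $x$, and the first of these facts forces $\sigma'=\sigma$. Thus every $\sigma\in\mathcal C$ fixes $x$, and $x\in\Ztr$.

Conversely, let $t\in\Ztr$. Every root of $\Psi(X)\Psi(X+t)$ has a real conjugate, so Lemma \ref{fekete} gives an $x\in\Ztr\subset\oo_\bL$ for which $\Psi(x)\Psi(x+t)$ is a unit. This proves the claim. So $\Ztr$ is diophantine over $\oo_\bL$, and by Corollary \ref{sandwich} so is $\Z$.
\end{proof}

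\part{Diophantine sets in infinite extensions: results and questions}

\section{Computably enumerable sets}

The device of evaluating a polynomial by means of a congruence is adapted from Denef \cite{De1}.

\begin{proof}[Proof of Theorem \ref{dprm}]
Since $\Z$ is diophantine over $\oo_\bL$, so is every computably enumerable relation on $\Z$. Let $f_1,f_2,\dots$ be a computable list of $\Z[X]$. We first show that the relation $\gamma=f_j(\theta)$, in the variables $\gamma,\theta,j$, is diophantine over $\oo_\bL$.

Let $D$ be as in Corollary \ref{D}, and let $\ell_j$ be its leading coefficient raised to the power $\max(0,\deg f_j)$. Given $j$ and a positive integer $B$, we can compute a positive integer $T$ such that
\[
h(\theta-T)\ge h\bigl(\ell_j(f_j(\theta)-\gamma)\bigr)\quad\text{whenever }h(\theta),h(\gamma)\le\log B .
\]
Indeed, the left side is at least $\log T-\log2B$, and the right side has a computable bound in terms of $j$ and $B$. Let $r\in\Z[X]$ be the remainder of $\ell_jf_j(X)$ on division by $D(X-T)$. The integers $T$ and $\ell_j$, and the $\deg D$ coefficients of $r$, are computable functions of $(j,B)$. Hence the condition that for some positive integer $B$
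\begin{equation}\label{eval}
D(\theta)D(\gamma)\mid B\qquad\text{and}\qquad D(\theta-T)\mid r(\theta)-\ell_j\gamma
\end{equation}
is diophantine.

The second relation in \eqref{eval} says that $D(\theta-T)$ divides $\beta:=\ell_j(f_j(\theta)-\gamma)$. So if $\gamma=f_j(\theta)$, then \eqref{eval} holds for a suitable $B$. Conversely, the first relation gives $h(\theta),h(\gamma)\le\log B$ by Corollary \ref{D}. If $\beta\ne0$, the second then gives
\[
h(\beta)\ge\nn(D(\theta-T))>h(\theta-T)\ge h(\beta),
\]
a contradiction. So \eqref{eval} defines the relation $\gamma=f_j(\theta)$.

Now let $\omega\in\oo_K$ generate $K$, and let $S'$ be the set of all conjugates over $\Q$ of elements of $S\times\{\omega\}$. It is computably enumerable, and $\alpha\in S$ if and only if $(\alpha,\omega)\in S'$. So we may assume that $K=\Q$.

Let $J$ be the set of tuples $(j_0,\dots,j_n,b)$ of positive integers such that $f_{j_0}$ is irreducible over $\Q$ and $(f_{j_1}(\theta)/b,\dots,f_{j_n}(\theta)/b)\in S$ for one, and hence every, root $\theta$ of $f_{j_0}$. This set is computably enumerable. By the primitive element theorem, $\alpha\in\oo_\bL^n$ lies in $S$ if and only if there are $\theta\in\oo_\bL$ and $(j_0,\dots,j_n,b)\in J$ with $f_{j_0}(\theta)=0$ and $f_{j_l}(\theta)=b\alpha_l$ for $1\le l\le n$. This condition is diophantine.
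\end{proof}

\begin{corollary}
Let $\bL$ be $\Qtr$ or $\Qab$. A subset of $\oo_\bL^n$ is diophantine over $\oo_\bL$ if and only if it is computably enumerable and stable under $\Gal(\bL/K)$ for some number field $K\subset\bL$.
\end{corollary}

\begin{proof}
The condition is sufficient by Theorems \ref{uniform} and \ref{dprm}. It is necessary because $\oo_\bL$ is computably enumerable and a diophantine definition has only finitely many coefficients.
\end{proof}

In particular, subfields of infinite degree can have diophantine rings of integers. For example, the ring of integers of $\Qab\cap\R$ is diophantine over $\Ztr$.

\section{Two questions}

\begin{question}\label{q1}
Is $\Z$ diophantine over $\oo_\bL$ for every finite extension $\bL$ of a totally real field?
\end{question}

The answer is yes when the degree of the extension is at most $2$, when the base field is $\Qtr$, and, by \cite{KP,ABHS}, when the base field is a number field. We do not know it for $\Qab(\sqrt[3]2)$. By Proposition \ref{capture} and Corollary \ref{sandwich}, it would be enough to find a diophantine set of totally real numbers that approximates the integers.

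\begin{question}
Does Theorem \ref{main2} hold for every algebraic extension $\bL$ of $K$?
\end{question}

Our proof uses the hypothesis on $\bL$ only through Corollary \ref{D}.

\end{document}
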